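# The Semi-Classical Limit from the Dirac–Maxwell Equations with Dirac Sea to Vlasov–Maxwell Equations with Schwinger Pair Creation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Vlasov–Maxwell system with Schwinger source term and Pauli blocking from the self-consistent Dirac–Maxwell equations with a filled Dirac sea. The fields are plane-symmetric and of arbitrary strength, the interaction is not smeared, and the result is global in time. A trace-norm estimate gives bounds that are uniform in the semi-classical parameter. The source term comes from a Landau–Zener boundary layer at zero momentum. For every applied field, the limit solves the kinetic system up to an interference term, which vanishes outside an explicit set of resonant points. For generic continuous applied fields this set is negligible, and the closed, irreversible kinetic system holds for all times. Until the field first reverses, the limit is unique and is given by an explicit nonlinear wave equation.

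## 1 Introduction

In mean-field quantum electrodynamics, the electron–positron field is described by an orthogonal projection $\gamma$ on a space of spinors. It solves

$$i\hbar\,\partial_t\gamma=[\alpha\cdot(-i\hbar\nabla-A)+m\beta-A_0,\ \gamma].\tag{1.1}$$

In the vacuum, all states of negative energy are occupied, and positrons are holes in this Dirac sea. The potentials solve Maxwell's equations with the charge and current of $\gamma$, counted relative to the vacuum.

For given fields and fixed mass, the limit $\hbar\to0$ of the Dirac equation was studied in [6, 22] and, for rough time-dependent potentials, by Golse, Leopold, Mauser, Möller and Saffirio [7]. A convergence rate is given in [8]. The limit consists of two uncoupled Vlasov equations. The paper [7] asks for a classical description of antimatter, and singles out the self-consistent problem as open, with the indefinite energy as one obstacle. Self-consistent limits are known for related equations without a Dirac sea [17, 18, 19].

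In a strong field, matter and antimatter do not decouple. An electric field $E$ creates pairs at the rate $E^2e^{-\pi m^2/|E|}/4\pi^3$ per unit volume [20]. The pairs are accelerated, their current discharges the field, and a plasma oscillation starts. Since [5, 12], this *back-reaction* has been modelled by adding Schwinger's rate to the Vlasov–Maxwell system as a source at zero momentum. Kluger, Eisenberg, Svetitsky, Cooper and Mottola [13] found numerically that this model, with a Pauli blocking factor, reproduces the mean-field dynamics. Formal analyses include [1, 9, 14]. To our knowledge, there has been no rigorous derivation, even for spatially homogeneous fields.

The closest mathematical results are linear. Fermanian Kammerer [2] identified $m\sim\sqrt\hbar$ as the scale at which the two energy branches exchange mass. She described one such passage in a given smooth field, using the two-scale Wigner measures of [3]. Landau–Zener transitions in given potentials were turned into Markov processes and kinetic models in [4, 15]. For the Dirac sea, an electrostatic mean-field evolution was constructed in [11], and the Euler–Heisenberg energy of static magnetic fields was derived in [10].

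We treat the nonlinear problem for fields that depend on time and on one space variable, as in a plate capacitor. Informally, our result is the following.

**Theorem.** *Start the Dirac–Maxwell system in the vacuum and apply an electric field of arbitrary strength. As $\varepsilon\to0$, along subsequences, the electron and positron distributions and the self-consistent field converge for all times. For a generic applied field, every limit solves the Vlasov–Maxwell system with source*

$$|E|\,e^{-\pi\mu^2/|E|}\,(1-f_+^{\rm in}-f_-^{\rm in})\,\delta_0(v),$$

*where $\mu$ is the transverse mass and $f^{\rm in}_\pm$ are the occupation numbers of the particles that are just coming to rest.*

### 1.1 The relativistic Vlasov equation with pair creation

Let $\nu$ be a finite measure with compact support in $(0,\infty)$, the density of transverse states. There are two main examples (Appendix A).

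- In one space dimension, $\nu=\delta_m$.
- In three space dimensions, $d\nu_\Lambda=\pi^{-1}\mathbf 1_{[m,\Lambda]}\,\mu\,d\mu$, where $\Lambda$ is a cutoff on the transverse momentum.

The unknowns are the occupation numbers $f_\pm(t,x,v,\mu)\in[0,1]$ of electrons and positrons, with $x,v\in\mathbb R$. With $T=e^{-\pi\mu^2/|E|}$, the system reads

$$\partial_tf_\pm+\operatorname{sgn}(v)\,\partial_xf_\pm\pm E\,\partial_vf_\pm=|E|\big[T(1-f^{\rm in}_+-f^{\rm in}_-)+c\big]\delta_0(v),\tag{1.2}$$

$$E=E_{\rm ext}+E_{\rm ind},\qquad(\partial_xE_{\rm ind},-\partial_tE_{\rm ind})=(\rho,J)=\int(1,\operatorname{sgn}v)(f_+-f_-)\frac{dv\,d\nu}{2\pi}.\tag{1.3}$$

Initially $f_\pm=0$ and $E_{\rm ind}=0$. The function $c(t,x,\mu)$ accounts for interference. The *closed system* is the one with $c=0$.

The one-sided traces $f^a_\pm$ at $v=0$, for $a\in\{1,-1\}$, are defined on $\{E\ne0\}$ by Green's formula

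$$(\partial_t+a\partial_x\pm E\partial_v)(\mathbf 1_{av>0}f_\pm)=\pm aE\,f_\pm^a\,\delta_0(v).\tag{1.4}$$

We put $f_\pm^{\rm in}=f_\pm^{\mp\operatorname{sgn}E}$ and $f_\pm^{\rm out}=f_\pm^{\pm\operatorname{sgn}E}$. Equation (1.2) means that (1.4) holds in the sense of distributions, with

$$f_\pm^{\rm out}-f_\pm^{\rm in}=T(1-f_+^{\rm in}-f_-^{\rm in})+c.\tag{1.5}$$

### 1.2 The Dirac–Maxwell equations with Dirac sea

Let $\ell=\sqrt\varepsilon$, $p=-i\varepsilon\partial_x$ and $q=p/\ell$. With the Pauli matrices $\sigma_j$, set

$$h(q)=\sigma_3q+\mu\sigma_1,\qquad\Pi_\pm(q)=\frac12\Big(1\pm\frac{h(q)}{\sqrt{q^2+\mu^2}}\Big).$$

For each $\mu$, the state $\gamma_\mu$ is a projection on $L^2(\mathbb R,\mathbb C^2)$. In plane symmetry, (1.1) becomes

$$i\varepsilon\partial_t\gamma_\mu=[H,\gamma_\mu],\qquad H=\sigma_3p+\sqrt\varepsilon\,\mu\sigma_1-V,\qquad\gamma_\mu(0)=\Pi_-(q).\tag{1.6}$$

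Here $V=\int_{-\infty}^xE^\varepsilon$ and $E^\varepsilon=E^\varepsilon_{\rm ext}+E^\varepsilon_{\rm ind}$. With $Q_\mu=\gamma_\mu-\Pi_-(q)$, Maxwell's equations are

$$(\partial_xE_{\rm ind}^\varepsilon,-\partial_tE^\varepsilon_{\rm ind})=(\rho^\varepsilon,J^\varepsilon)=\varepsilon\int\operatorname{tr}\big((1,\sigma_3)Q_\mu(t,x,x)\big)d\nu,\qquad E^\varepsilon_{\rm ind}(0)=0.\tag{1.7}$$

In physical terms, $\varepsilon=e^2$. This is the weak coupling limit with field strengths of the order of the critical field $m^2/e$, and $\ell$ is the Compton scale.

The Wigner distributions $f_\pm^\varepsilon$ of the electrons and of the holes are defined by

$$\int f^\varepsilon_\pm\,\phi(x)g(v)\,dx\,dv=\pm2\pi\varepsilon\operatorname{Tr}\big(\phi(x)g(\pm p)\,\Pi_\pm(q)Q_\mu\Pi_\pm(q)\big).\tag{1.8}$$

Their convergence is understood against test functions $\phi(t,x)g(v)\chi(\mu)$, integrated with $dt\,d\nu$.

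### 1.3 Analogy with boundary layers

In [7], the singular term of the Wigner equation forces the Wigner matrix to commute with the Dirac symbol. Here the spectral gap closes at $p=0$. In the layer $|p|\sim\ell$ the singular term is balanced by the electric force, and the constraint is replaced by

$$E\,\partial_qZ+i[h(q),Z]=0.$$

As with a Knudsen layer in gas dynamics, solving this equation produces the boundary condition (1.5). That condition closes only if the two incoming beams are incoherent. We prove this from the dynamics.

## 2 Main results

Let $\mathcal X$ be the Fréchet space $C([0,\infty);L^1(\mathbb R)\cap C_0(\mathbb R))$. We assume that $E^\varepsilon_{\rm ext}\in C([0,\infty);W^{1,1})$ and that

$$E^\varepsilon_{\rm ext}\to E_{\rm ext}\ \text{ in }\mathcal X,\qquad\ell\sup_{t\le\tau}\|\partial_xE^\varepsilon_{\rm ext}(t)\|_{L^1}\to0\ \text{ for all }\tau.\tag{H}$$

The second condition says that the applied field varies slowly on the Compton scale. Every $E_{\rm ext}\in\mathcal X$ has such approximations, for instance its mollifications at scale $\varepsilon^{1/4}$.

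**Theorem 1.** *Assume (H). For each $\varepsilon$, the system (1.6)–(1.7) has a unique global solution with $E^\varepsilon_{\rm ind}\in C([0,\infty);W^{1,1})$. Every sequence $\varepsilon\to0$ has a subsequence along which*

$$E^\varepsilon_{\rm ind}\to E_{\rm ind}\ \text{ in }C([0,\infty);L^1_{\rm loc}),\qquad f^\varepsilon_\pm\to f_\pm.$$

*The limit satisfies $0\le f_\pm\le1$, and $E_{\rm ind}$ is Lipschitz on bounded time intervals. It solves (1.2)–(1.3) for all times, with*

$$c^2\le4T(1-T)\min(f_+^{\rm in},f_-^{\rm in}).\tag{2.1}$$

The next definition locates the interference term. Let $\Omega=\mathbb R^2\times\{1,-1\}$, and let $E$ be a continuous field.

**Definition 1.** A *broken ray* is a continuous curve $(x(s),p(s))$, $0\le s\le t$, with $\dot p=E(s,x(s))$ and $\dot x\in\{1,-1\}$. Its direction $\dot x$ changes at finitely many times in $(0,t)$, and at each of them $p=0$ and $E\ne0$. Its *initial state* is $(x(0),p(0),\dot x(0))\in\Omega$.

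Let $z=(t,x)$ with $t>0$ and $E(z)\ne0$. We denote by $\mathcal C_a(z)$ the set of initial states, with $p(0)\neq0$, of the broken rays that reach $z$ with $p=0$ and direction $a$. The point $z$ is *resonant* if $\mathcal C_1(z)\cap\mathcal C_{-1}(z)\ne\emptyset$.

**Theorem 2.** *Let $(f_\pm,E)$ be a limit as in Theorem 1.*

*(a) One has $c=0$ almost everywhere outside the resonant set of $E$.*

*(b) If $z$ is resonant, then $E$ changes sign at least twice along some curve with $|\dot x|=1$ that ends at $z$.*

*(c) There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$, independent of $\nu$, with the following property. If $E_{\rm ext}\in\mathcal G$, then the resonant set of every limit is negligible. Hence every limit solves the closed system for all $t\ge0$.*

By (b), the closed system describes the first discharge and the first reversal of the field for *every* applied field. During the first discharge the limit can be computed. Define the Lipschitz function

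$$g_\nu(E)=\frac E\pi\int e^{-\pi\mu^2/|E|}\,d\nu.$$

**Theorem 3.** *Assume (H), and let $u$ be the continuous solution of*

$$(\partial_t^2-\partial_x^2)u=-g_\nu(E_{\rm ext}+u),\qquad u(0)=\partial_tu(0)=0.\tag{2.2}$$

*Suppose that $E_{\rm ext}+u>0$ on a closed backward light cone $\Delta\subset\{t\ge0\}$. Then the whole family $E^\varepsilon_{\rm ind}$ converges to $u$ in $L^1(\Delta)$, and the source in $\Delta$ is $|E|T\delta_0(v)$.*

In three dimensions,

$$g_{\nu_\Lambda}(E)=\frac{E|E|}{2\pi^3}\big(e^{-\pi m^2/|E|}-e^{-\pi\Lambda^2/|E|}\big).$$

The transverse cutoff can be removed after the semi-classical limit.

**Theorem 4.** *Let $E_{\rm ext}\in\mathcal G$, and let $(f^\Lambda_\pm,E^\Lambda)$ be any limit for $\nu=\nu_\Lambda$. Along a subsequence $\Lambda\to\infty$, $E^\Lambda$ converges locally uniformly and $f_\pm^\Lambda$ converges weakly\*. The limit is a global solution of the closed system with $d\nu=\pi^{-1}\mu\,d\mu$ on $[m,\infty)$.*

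**Remark 1.** For this last measure, $\int|E|T\,d\nu/2\pi=E^2e^{-\pi m^2/|E|}/4\pi^3$, which is Schwinger's rate. The two species carry opposite charges in (1.3) because the sea is filled.

**Remark 2.** When $c=0$, the map $(f_+^{\rm in},1-f_-^{\rm in})\mapsto(f_+^{\rm out},1-f_-^{\rm out})$ is doubly stochastic. It therefore produces Fermi–Dirac entropy, although $\gamma_\mu$ remains a projection. No noise or phase averaging is put into the quantum model.

**Remark 3.** Several questions are left open.

- We do not treat fields without plane symmetry.
- We do not prove uniqueness for the kinetic system after the field has reversed.
- We do not decide whether $c$ vanishes for all times for a given smooth applied field. We expect $c\ne0$ when the total field is periodic in time.
- Since $\varepsilon\to0$ is taken before $\Lambda\to\infty$, charge renormalization, which is of order $\varepsilon\log\Lambda$, does not appear.

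### 2.1 Notation

We write $\operatorname{tr}$ for the matrix trace, $\operatorname{Tr}$ for the operator trace and $\|\cdot\|_1$ for the trace norm. The symbols $O_1$ and $o_1$ denote errors in trace norm. Matrix entries are indexed by the eigenvalues $a\in\{1,-1\}$ of $\sigma_3$.

Let $D=-i\partial_x$ and $[g]=\sum_{n\in\mathbb Z}\|g\|_{L^2(n,n+1)}$. The class $S^0$ consists of the matrix functions with $|G^{(j)}(q)|\le C_j\langle q\rangle^{-j}$ for all $j$. Note that $\Pi_\pm\in S^0$ and $\Pi_\pm'=O(\langle q\rangle^{-2})$.

Constants may depend on $\nu$, on the applied field and on a time horizon $\tau$, but not on $\varepsilon$. We usually omit $\mu$. Weak limits are taken jointly in $\mu$, and statements about them hold for $\nu$-almost every $\mu$.

## 3 Proof of the main theorems

### 3.1 Outline of the proof

In Section 3.2 we bound the trace norm of $Q$ linearly in terms of the field. This gives global existence and compactness without any use of the energy. In Section 3.3 we take limits of arbitrary bounded solutions of the von Neumann equation on the momentum scales $1$ and $\ell$, and we match the two limits.

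In Section 3.4 we apply this to all macroscopic initial observables at once. This attaches to each space-time point a positive matrix-valued measure on $\Omega$. At a non-resonant point its diagonal entries are mutually singular, so its off-diagonal entry vanishes. Genericity follows because the induced field is Lipschitz and cannot compensate for small rapid oscillations of the applied field.

### 3.2 Preliminaries

**Lemma 1.** *Let $r>0$ and $w\in W^{1,1}(\mathbb R)$. Then*

$$\|w(x)g(rD)\|_1\le C\big(r^{-1}\|w\|_{L^1}+\|w'\|_{L^1}\big)[g].\tag{3.1}$$

*If $V'=w$ and $G$ lies in a bounded subset of $S^0$, then*

$$\Big\|\frac ir[G(rD),V]-w\,G'(rD)\Big\|_1\le C\|w'\|_{L^1}.\tag{3.2}$$

*Proof.* By scaling we may take $r=1$. The Birman–Solomyak inequality [21, Theorem 4.5] states that $\|w(x)g(D)\|_1\le C[w][g]$. Since $[w]\le\|w\|_{L^1}+\|w'\|_{L^1}$, this gives (3.1).

Away from $0$, the convolution kernel $k$ of $G(D)$ satisfies $|k^{(j)}(s)|\le C_j|s|^{-1-j}\langle s\rangle^{-2}$ [23, Chapter VI, §4]. By Taylor's formula, the operator in (3.2) has the kernel

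$$ik(x-y)\big(V(y)-V(x)-w(x)(y-x)\big)=i\int w'(b)\,k_0(x-b,y-b)\,db,$$

where $k_0(x,y)=\mathbf 1_{xy<0}\,|y|\,k(x-y)$. It suffices to show that $k_0$ is trace class.

Split $k$ smoothly into pieces supported where $|x-y|\sim2^j$, $j\in\mathbb Z$. On each of the two quadrants $xy<0$, the $j$-th piece of $k_0$ is the restriction of $\langle2^j\rangle^{-2}\kappa_j(2^{-j}x,2^{-j}y)$, with $\kappa_j$ bounded in $C_c^\infty(\mathbb R^2)$. Its trace norm is at most $C2^j\langle2^j\rangle^{-2}$, which is summable. ∎

In particular, $[G(rD),\phi]=O_1(1)$ for $r\le1$ when $\phi\in C_c^\infty$, $G\in S^0$ and $[G']<\infty$.

**Proposition 1.** *The system (1.6)–(1.7) has a unique global solution. Uniformly for $t\le\tau$ and $\mu\in\operatorname{supp}\nu$,*

$$\varepsilon\|Q_\mu\|_1+\|E^\varepsilon_{\rm ind}\|_{W^{1,1}}+\|\partial_tE^\varepsilon_{\rm ind}\|_{L^1}\le C,\tag{3.3}$$

$$\limsup_{\varepsilon\to0}\ \varepsilon\|\mathbf 1_{|p|>M}\,Q_\mu\|_1\le C/M.\tag{3.4}$$

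*Proof.* Let a field $E^\varepsilon\in C([0,\tau];W^{1,1})$ be given. Then $V$ is bounded, and $H$ generates a unitary propagator $U(t,s)$. Duhamel's formula gives

$$Q(t)=-\int_0^tU(t,s)K(s)U(s,t)\,ds,\qquad K=\frac i\varepsilon[\Pi_-(q),V].$$

By Lemma 1 with $r=\ell$,

$$K=\ell^{-1}E^\varepsilon\,\Pi_-'(q)+O_1\big(\ell^{-1}\|\partial_xE^\varepsilon\|_{L^1}\big).\tag{3.5}$$

Hence $N(t)=\varepsilon\sup_\mu\|Q_\mu(t)\|_1$ satisfies

$$N(t)\le C\int_0^t\big(\|E^\varepsilon\|_{L^1}+\ell\|\partial_xE^\varepsilon\|_{L^1}\big)ds.\tag{3.6}$$

Since $\operatorname{tr}\Pi_-(q)$ is constant, $\operatorname{Tr}(\phi K)=0$ for scalar $\phi(x)$. Therefore $\partial_t\rho^\varepsilon+\partial_xJ^\varepsilon=0$. The function $\tilde E=-\int_0^tJ^\varepsilon ds$ thus satisfies both equations in (1.7), and

$$\|\partial_x\tilde E\|_{L^1}+\|\partial_t\tilde E\|_{L^1}\le CN(t),\qquad\|\tilde E\|_{L^1}\le C\int_0^tN\,ds.\tag{3.7}$$

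The operator $K$ is linear in the field. Two propagators differ in norm by at most $\varepsilon^{-1}$ times the space-time $L^1$ distance of their fields. So, for fixed $\varepsilon$, the map $E^\varepsilon_{\rm ind}\mapsto\tilde E$ is a contraction on a ball of $C_tW^{1,1}$ for short times, and the same estimate gives uniqueness.

The bounds (3.6) and (3.7) are linear. By (H) and Gronwall's lemma they give global existence and (3.3). In particular, $E^\varepsilon$ is bounded in $L^1\cap L^\infty$, and $\ell\|\partial_xE^\varepsilon\|_{L^1}\to0$.

Next, $\frac i\varepsilon[H,p]=E^\varepsilon$ is bounded. Hence $\|p\,U(t,s)\mathbf 1_{|p|\le1}\|\le C$, and

$$\|\mathbf 1_{|p|>M}U(t,s)K\|_1\le CM^{-1}\|K\|_1+\|\mathbf 1_{|p|>1}K\|_1.$$

The last term is $o(\varepsilon^{-1})$, by the adjoint of (3.5), by (3.1), and because $[\mathbf 1_{|q|>1/\ell}\Pi_-']\to0$. This proves (3.4). ∎

By (3.3) and the Arzelà–Ascoli theorem, we may pass to a subsequence along which $E^\varepsilon\to E$ in $C([0,\infty);L^1_{\rm loc})$. On bounded time intervals, the limit is bounded in $L^1\cap L^\infty$.

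### 3.3 Proof of Theorem 1

Let $X^\varepsilon(t)=U(t,0)X^\varepsilon(0)U(0,t)$ be a uniformly bounded family of self-adjoint operators, where $U$ is the self-consistent propagator.

**Lemma 2.** *Along a subsequence there are bounded Hermitian matrix functions $W(t,x,p)$, $W^0(x,p)$ and $Z(t,x,q)$ such that, for $\phi\in C_c^\infty([0,\infty)\times\mathbb R)$ and $g\in C_c^\infty(\mathbb R;\mathbb C^{2\times2})$,*

$$2\pi\varepsilon\int\operatorname{Tr}\big(\phi\,g(p)X^\varepsilon\big)dt\to\int\phi\operatorname{tr}(gW),\qquad2\pi\ell\int\operatorname{Tr}\big(\phi\,g(q)X^\varepsilon\big)dt\to\int\phi\operatorname{tr}(gZ).\tag{3.8}$$

*The function $W^0$ is defined like $W$, at the fixed time $0$. These limits have the following properties.*

*(i) They are linear in $X^\varepsilon$, equal to $I$ if $X^\varepsilon=1$, and nonnegative if $X^\varepsilon\ge-o(1)$.*

*(ii) In (3.8) one may replace $\phi$ by $\phi E^\varepsilon$ on the left and by $\phi E$ on the right.*

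*(iii) On the left one may replace $g$ by $g^\varepsilon$, provided $[g]<\infty$ and $[g^\varepsilon-g]\to0$.*

*Proof.* Let $r=\varepsilon$ or $r=\ell$. By (3.1) the pairings are bounded, so a subsequence converges to a distribution.

Let $\phi=\phi_1^2$ with $\phi_1$ real, and let $g\ge0$. Then $\phi\,g(rD)$ differs by $O_1(1)$ from the nonnegative operator $\phi_1g(rD)\phi_1$. The trace of the latter is $(2\pi r)^{-1}\int\phi\operatorname{tr}g$. This proves (i). Applying (i) to $C\pm X^\varepsilon$ shows that the limits are bounded functions.

Property (iii) follows from (3.1). For (ii), let $E_1$ be smooth. By (3.1) and $r\|\partial_xE^\varepsilon\|_{L^1}\to0$, replacing $E^\varepsilon$ by $E_1$ costs at most $C\|\phi(E-E_1)\|_{L^1}+o(1)$. This can be made arbitrarily small. ∎

**Lemma 3.** *For almost every $(t,x)$,*

$$E\,\partial_qZ+i[h,Z]=0.\tag{3.9}$$

*Where $E\ne0$, the limits $Z_{aa}(\pm\infty)$ as $q\to\pm\infty$ exist. For $a\in\{1,-1\}$ and both signs,*

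$$(\partial_t+a\partial_x+E\partial_p)\big(\mathbf 1_{\pm p>0}W_{aa}\big)=\pm E\,Z_{aa}(\pm\infty)\,\delta_0(p),\tag{3.10}$$

*with initial datum $\mathbf 1_{\pm p>0}W^0_{aa}$.*

*Proof.* Let $B=\phi(t,x)G(q)$, where $G$ has compact support and stays in a bounded subset of $S^0$. By (3.2),

$$\dot B:=\partial_tB+\frac i\varepsilon[H,B]=(\partial_t\phi+\sigma_3\partial_x\phi)G(q)+\ell^{-1}\phi\,\big(i[h,G]+E^\varepsilon G'\big)(q)+o_1(\varepsilon^{-1}).$$

We multiply the identity

$$\operatorname{Tr}\big(B(0)X^\varepsilon(0)\big)+\int_0^\infty\operatorname{Tr}(\dot BX^\varepsilon)\,dt=0$$

by $2\pi\varepsilon$ and pass to the limit, for two choices of $G$.

First let $G$ be independent of $\varepsilon$. The initial term and the first term of $\dot B$ contribute $O(\ell)$. Lemma 2 gives $\int\phi\operatorname{tr}\big((i[h,G]+EG')Z\big)=0$, which is (3.9).

Since $\Pi_s$ commutes with $h$, for $s=\pm$, equation (3.9) implies

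$$E\,\partial_q\operatorname{tr}(\theta\Pi_sZ)=E\operatorname{tr}\big((\theta\Pi_s)'Z\big)\tag{3.11}$$

for every smooth scalar $\theta(q)$. Take $\theta=1$. As $\Pi_s'$ is integrable, the limits $Z_{aa}(\pm\infty)$ exist where $E\neq0$.

Now fix $a$ and the sign $\pm$, and put $s=\pm a$. Then $\Pi_s(q)$ tends to the projection on the $a$-th coordinate as $q\to\pm\infty$. Choose a smooth $\theta$ equal to $1$ near $\pm\infty$ and to $0$ near $\mp\infty$. For scalar $g\in C_c^\infty$, take

$$G(q)=g(\ell q)\,\theta(q)\,\Pi_s(q).$$

This family is bounded in $S^0$ and commutes with $h$. Moreover,

$$\ell^{-1}G'(q)=g'(p)\,(\theta\Pi_s)(p/\ell)+\ell^{-1}g(\ell q)\,(\theta\Pi_s)'(q).$$

Apply the first limit in (3.8) to $G$ and to the first summand. Apply the second limit to the second summand. By (3.11), this second contribution tends to

$$g(0)\int\phi E\operatorname{tr}\big((\theta\Pi_s)'Z\big)\,dq\,dx\,dt=\pm g(0)\int\phi\,E\,Z_{aa}(\pm\infty)\,dx\,dt.$$

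The resulting identity is the weak form of (3.10), tested with $\phi\otimes g$. ∎

Where $E\ne0$, Appendix B associates with $Z$ two matrices $Z^{\rm in}$ and $Z^{\rm out}$. Both depend linearly and monotonically on $Z$. Their diagonal entries are $Z_{aa}(-\operatorname{sgn}(E)\infty)$ and $Z_{aa}(\operatorname{sgn}(E)\infty)$, respectively, and

$$Z^{\rm out}=\mathsf SZ^{\rm in}\mathsf S^*,\qquad\mathsf S=\begin{pmatrix}\sqrt T&\sqrt{1-T}\\-\sqrt{1-T}&\sqrt T\end{pmatrix}.\tag{3.12}$$

*Proof of Theorem 1.* Take $X^\varepsilon=\gamma$. Then $0\le W,Z\le I$ and $W^0_{aa}=\mathbf 1_{ap<0}$. With $a=\operatorname{sgn}v$, define

$$f_+(v)=W_{aa}(p=v),\qquad f_-(v)=1-W_{aa}(p=-v).$$

Since $[\Pi_\pm(q),\phi]=O_1(1)$, Lemma 2 gives $f^\varepsilon_\pm\to f_\pm$. Equation (3.10) becomes (1.4), with zero initial data.

Now let $a=\operatorname{sgn}E$. The traces are

$$f_+^{\rm in}=Z^{\rm in}_{-a,-a},\qquad f_+^{\rm out}=Z^{\rm out}_{aa},\qquad f_-^{\rm in}=1-Z^{\rm in}_{aa},\qquad f_-^{\rm out}=1-Z^{\rm out}_{-a,-a}.$$

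Thus (3.12) gives (1.5), with

$$c=2a\sqrt{T(1-T)}\operatorname{Re}Z^{\rm in}_{1,-1}.\tag{3.13}$$

The determinants of $Z^{\rm in}$ and $I-Z^{\rm in}$ are nonnegative. This proves (2.1).

By finite speed of propagation in (1.4), $f_\pm$ vanishes for $|v|>t\sup_{[0,t]\times\mathbb R}|E|$.

To pass to the limit in (1.7), insert a smooth cutoff $\chi(p/M)$ in front of $Q$. By (3.4), the error in the limit is $O(1/M)$. Lemma 2 then shows that $(\rho^\varepsilon,J^\varepsilon)$ converges in distributions to

$$\int\sum_a(1,a)\big(W_{aa}-\mathbf 1_{ap<0}\big)\frac{dp\,d\nu}{2\pi}=(\rho,J).$$

This is (1.3). Since $f_\pm$ is bounded and compactly supported in $v$, both $\rho$ and $J$ are bounded. Hence $E_{\rm ind}$ is Lipschitz. ∎

### 3.4 Proof of Theorem 2

We now know that $E$ is continuous. The *straight ray* with initial state $(x_0,p_0,a)\in\Omega$ is

$$x(t)=x_0+at,\qquad p(t)=p_0+\int_0^tE(s,x_0+as)\,ds.$$

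Its *rest points* are the points $(t,x(t))$ at which $p(t)=0$.

For fixed $x_0$, the function $p(t)-p_0$ is $C^1$. By Sard's lemma, almost every straight ray has finitely many rest points in each bounded time interval, and $E\ne0$ at all of them. For each $a$ and each measurable $F\ge0$, the one-dimensional area formula gives

$$\int|E|\,F\,dt\,dx=\int\sum_{\text{rest points }z}F(z)\,dx_0\,dp_0.\tag{3.14}$$

In particular, a property holds almost everywhere on $\{E\ne0\}$ if and only if it holds at all rest points of almost every straight ray of direction $a$.

**Lemma 4.** *In the setting of Lemma 3, the following holds along almost every straight ray of direction $a$. The function $W_{aa}$ starts from $W^0_{aa}$ and is constant between rest points. It equals $Z^{\rm in}_{aa}(z)$ just before a rest point $z$, and $Z^{\rm out}_{aa}(z)$ just after it.*

*Proof.* In the variables $(t,x_0,p)$, the operator in (3.10) is $\partial_t+E\partial_p$. By mollification, we may use continuous test functions whose derivatives in $t$ and $p$ are continuous.

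Take $\psi\big(t,x_0,p-\int_0^tE(s,x_0+as)ds\big)$ with $\psi$ smooth, and use (3.14). Along almost every ray, the time derivative of $\mathbf 1_{\pm p>0}W_{aa}$ is then a sum of Dirac masses at the rest times, with weights $\pm\operatorname{sgn}(E)Z_{aa}(\pm\infty)$. This function vanishes on one side of each rest time, and the claim follows. ∎

For real $\varphi\in C_c(\Omega)$, let $\operatorname{Op}(\varphi)$ be the Toeplitz (coherent state) quantization of the matrix $\operatorname{diag}(\varphi(\cdot,1),\varphi(\cdot,-1))$. It is linear and positive, and $\|\operatorname{Op}(\varphi)\|\le\|\varphi\|_\infty$.

We apply Lemmas 2–4 to $X^\varepsilon(0)=\operatorname{Op}(\varphi)$, for which $W^0_{aa}=\varphi(\cdot,a)$. By separability, one further subsequence serves for all $\varphi$. By the Riesz theorem, for almost every $z$ with $E(z)\ne0$ there is a positive matrix-valued measure $\mathcal Z^{\rm in}(z)$ on $\Omega$, of total mass at most $I$, such that

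$$Z^{\rm in}[\varphi](z)=\int_\Omega\varphi\,d\mathcal Z^{\rm in}(z).$$

Put $\mathcal Z^{\rm out}=\mathsf S\mathcal Z^{\rm in}\mathsf S^*$.

**Lemma 5.** *For almost every $z$ with $E(z)\ne0$, the entry $\mathcal Z^{\rm in}_{aa}(z)$ is a probability measure carried by $\mathcal C_a(z)$.*

*Proof.* The graph of $\mathcal C_a$ is $\sigma$-compact, so the following functions with values in $[0,1]$ are measurable:

$$b_a^{\rm in}(z)=1-\mathcal Z_{aa}^{\rm in}(z)\big(\mathcal C_a(z)\big),\qquad b_a^{\rm out}(z)=1-\mathcal Z_{aa}^{\rm out}(z)\big(\mathcal C_1(z)\cup\mathcal C_{-1}(z)\big).$$

Since $\mathsf S$ is unitary,

$$b^{\rm out}_1+b^{\rm out}_{-1}\le b^{\rm in}_1+b^{\rm in}_{-1}.\tag{3.15}$$

Let $z_1,\dots,z_n$ be the rest points up to time $\tau$ of a straight ray of direction $a$. For almost every ray, Lemma 4 shows two things:

- $\mathcal Z^{\rm in}_{aa}(z_1)$ is the unit mass at the initial state of the ray;
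- $\mathcal Z^{\rm in}_{aa}(z_{j+1})=\mathcal Z^{\rm out}_{aa}(z_j)$.

A broken ray that ends at $z_j$ can be continued to $z_{j+1}$. Therefore $\mathcal C_1(z_j)\cup\mathcal C_{-1}(z_j)\subset\mathcal C_a(z_{j+1})$, and

$$b_a^{\rm in}(z_1)=0,\qquad b_a^{\rm in}(z_{j+1})\le b_a^{\rm out}(z_j).\tag{3.16}$$

Sum over $j$, integrate over the rays with $n\geq1$, and sum over $a$. By (3.14) and (3.15),

$$\sum_a\int b_a^{\rm out}(z_n)\,dx_0\,dp_0\le\int_{t\le\tau}|E|\sum_a\big(b_a^{\rm out}-b_a^{\rm in}\big)\,dt\,dx\le0.$$

All these integrals are finite, because $E\in L^1([0,\tau]\times\mathbb R)$.

Every rest point of the ray is the last one before some rational time $\tau$. Hence $b_a^{\rm out}=0$ almost everywhere. By (3.16), also $b_a^{\rm in}=0$. ∎

*Proof of (a).* Let $\Omega_\pm=\{(x,p,a):\pm ap>0\}$, and let $\varphi\in C_c(\Omega_\pm)$ with $0\le\varphi\le1$. Away from $p=0$, the matrix $\Pi_\pm(p/\ell)$ converges uniformly to $\operatorname{diag}(\mathbf 1_{\pm ap>0})$. Hence $\|\Pi_\mp(q)\operatorname{Op}(\varphi)\|\to0$, and so

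$$\operatorname{Op}(\varphi)\le\Pi_\pm(q)+o(1).$$

Let $Z^{\rm in}$ be the matrix associated with $\gamma$. Lemma 2(i) gives

$$Z^{\rm in}-\mathcal Z^{\rm in}(\Omega_-)\ge0,\qquad I-Z^{\rm in}-\mathcal Z^{\rm in}(\Omega_+)\ge0.$$

By Lemma 5, the sum of these two matrices has trace zero. Both therefore vanish, and $Z^{\rm in}=\mathcal Z^{\rm in}(\Omega_-)$.

At a non-resonant point, Lemma 5 shows that $\mathcal Z^{\rm in}_{1,1}$ and $\mathcal Z^{\rm in}_{-1,-1}$ are mutually singular. By positivity,

$$|\mathcal Z^{\rm in}_{1,-1}(A)|^2\le\mathcal Z^{\rm in}_{1,1}(A)\,\mathcal Z^{\rm in}_{-1,-1}(A)$$

for every Borel set $A$. Hence $\mathcal Z^{\rm in}_{1,-1}=0$, and (3.13) gives $c=0$. ∎

*Proof of (b).* Let $z=(t,x)$ be resonant. The two broken rays coincide up to a time $t_0$ at which exactly one of them turns. Both move at unit speed, so they can meet again only if both turn again.

Each ray thus has three rest times $t_0<t_1<t$, with $E\ne0$ at each. The integral of $E$ along the ray vanishes on $(t_0,t_1)$ and on $(t_1,t)$. So $E$ takes both signs on each of these intervals. ∎

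Since $E_{\rm ind}$ is locally Lipschitz, part (c) follows from (a) and the next proposition.

**Proposition 2.** *There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that the resonant set of $E_{\rm ext}+R$ is negligible for every $E_{\rm ext}\in\mathcal G$ and every locally Lipschitz function $R$.*

*Proof.* **Step 1: reduction.** Call $z=(t,x)\in[0,n]\times[-n,n]$ *$n$-resonant* if two broken rays with the same initial state reach $z$ with $p=0$ and opposite directions, and each of them satisfies the following two conditions:

- the times $0$, $t$ and the turning times are at least $1/n$ apart;
- $|E|\ge1/n$ at the turning points.

Every resonant point is $n$-resonant for some $n$.

Fix integers $n$ and $M$, and a time $t_0\in\frac1{2n}\mathbb N$ with $t_0\ge1/n$. Let $\mathcal R$ be the compact set of functions on $[0,n]\times[-2n,2n]$ whose supremum norm and Lipschitz constant are at most $M$. Let $\omega(E_{\rm ext})$ be the supremum, over $R\in\mathcal R$, of the measure of the $n$-resonant points of $E_{\rm ext}+R$ with $t_0\le t\le t_0+\frac1{2n}$.

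The set of pairs $(E,z)$ such that $z$ is $n$-resonant for $E$ is closed under uniform convergence of $E$. By Fatou's lemma and the compactness of $\mathcal R$, the function $\omega$ is upper semicontinuous. By Baire's theorem, it suffices to approximate every $E_0\in C_c^\infty$ by fields with arbitrarily small $\omega$.

**Step 2: the perturbation.** Put $t_1=t_0-\frac1{2n}$. Choose $\phi\in C_c^\infty(t_1,t_0)$ with integral $1$, and $\chi\in C_c^\infty$ equal to $1$ on $[-2n,2n]$. Define

$$E_\lambda=E_0+\sqrt\lambda\,\phi(t)\chi(x)\sin\frac{x-t}\lambda.$$

Then $E_\lambda\to E_0$ in $\mathcal X$ as $\lambda\to0$. Below, constants are independent of $\lambda$ and of $R\in\mathcal R$.

Let $z$ be an $n$-resonant point of $E_\lambda+R$ in the strip. Neither of its two rays turns after time $t_1$. Let $\zeta_a(z)$ be the position and momentum, at time $t_1$, of the ray that arrives with direction $a$. The oscillating factor is constant along the right-moving ray. Along the left-moving ray we integrate by parts. This gives

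$$\zeta_1(z)=L_1(z)-\Big(0,\sqrt\lambda\sin\frac{x-t}\lambda\Big),\qquad\zeta_{-1}(z)=L_{-1}(z)+O(\lambda^{3/2}),\tag{3.17}$$

where $L_{\pm1}$ are uniformly Lipschitz.

**Step 3: stability before $t_1$.** On $[0,t_1]$ the field is $E_0+R$, which is uniformly Lipschitz. Fix $\vartheta<1/(2n)$ so small that this field varies by at most $1/(2n)$ along any piece of a ray of duration $\vartheta$.

Consider two rays as in Step 1 with the same sequence of directions, whose corresponding turning times differ by at most $\vartheta$. Let $d(s)$ be their distance in the $(x,p)$-plane. We claim that

$$C^{-1}d(0)\le d(t_1)\le C\,d(0).\tag{3.18}$$

While the two directions agree, $d$ changes by a bounded factor, by Gronwall's lemma.

Let $s<s'$ be corresponding turning times. On $[s,s']$, the field along each ray has constant sign and modulus at least $1/(2n)$. One momentum vanishes at $s$ and the other at $s'$. Therefore

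$$s'-s\le2n\min\big(d(s),d(s')\big).$$

Also $|d(s')-d(s)|\le C(s'-s)$. So $d$ changes by a bounded factor on $[s,s']$ as well. There are at most $n^2$ turns, and (3.18) follows.

**Step 4: conclusion.** Classify the $n$-resonant points in the strip by the direction sequences of their two rays, and by the intervals of a grid of step $\vartheta$ that contain the turning times. The number of classes is bounded.

Let $z$ and $z'$ belong to the same class. Apply (3.18) to their two right-arriving rays, and then to their two left-arriving rays. These have the same initial states, so

$$|\zeta_1(z)-\zeta_1(z')|\le C|\zeta_{-1}(z)-\zeta_{-1}(z')|.$$

By (3.17),

$$\Big|\sin\frac{x-t}\lambda-\sin\frac{x'-t'}\lambda\Big|\le C\lambda^{-1/2}\big(|z-z'|+\lambda\big).$$

Consider a square of side $\lambda$ in the variables $(t,x-t)$. On the points of one class in this square, the sine stays in an interval of length $C\sqrt\lambda$. The class therefore fills at most a fraction $C\lambda^{1/4}$ of the square. Hence $\omega(E_\lambda)\le C\lambda^{1/4}$. ∎

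### 3.5 Proof of Theorems 3 and 4

*Proof of Theorem 3.* Consider any limit, and set

$$\rho_1=\int_{v>0}(f_+-f_-)\frac{dv\,d\nu}{2\pi}.$$

Equations (1.3) and (1.4) give

$$(\partial_t-\partial_x)E_{\rm ind}=-2\rho_1,\qquad(\partial_t+\partial_x)\rho_1=\frac E{2\pi}\int(f_+^1+f_-^1)\,d\nu,\tag{3.19}$$

with zero initial data.

Suppose that $E>0$ on $\Delta\cap\{t<t_*\}$. There, $p$ increases strictly along straight rays. Every rest point is therefore the first one on its ray, and that ray has $p_0<0$. By Lemma 4, $f^{\rm in}_\pm=0$. Then (2.1) gives $c=0$, and (1.5) gives $f_+^1=T$ and $f_-^1=0$.

Thus (3.19) is the equation (2.2) on $\Delta\cap\{t<t_*\}$. Since $g_\nu$ is Lipschitz, d'Alembert's formula and Gronwall's lemma give $E_{\rm ind}=u$ there.

By continuity, $E=E_{\rm ext}+u>0$ on the compact set $\Delta\cap\{t\le t_*\}$. So $t_*$ can be increased until $\Delta$ is exhausted. All limits coincide on $\Delta$, and hence the whole family converges. ∎

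*Proof of Theorem 4.* We omit the index $\Lambda$, and constants are independent of $\Lambda$. By Theorem 2(c), $c=0$. So the source is bounded in modulus by $|E|T$, and $\int T\,d\nu_\Lambda\le C|E|$.

Let $\mathcal N(t)=\int(f_++f_-)\,dx\,dv\,d\nu/2\pi$. Integrating (1.2) gives

$$\mathcal N(t)\le C\int_0^t\|E\|_{L^2}^2\,ds.$$

Testing (1.2) with $|v|$ and using (1.3) gives

$$\frac12\|E_{\rm ind}(t)\|_{L^2}^2+\int|v|(f_++f_-)\frac{dx\,dv\,d\nu}{2\pi}=\int_0^t\!\!\int E_{\rm ext}J\,dx\,ds\le C\int_0^t\mathcal N\,ds.$$

Gronwall's lemma bounds $\mathcal N$ on $[0,\tau]$. By (1.3), $E$ is then bounded in $L^1\cap L^\infty$.

Consequently, $f_\pm$ is supported in $|v|\le C$. Integrating (1.2) at fixed $\mu$ gives

$$\|f_\pm(t,\cdot,\cdot,\mu)\|_{L^1}\le Ce^{-\mu^2/C}.$$

Interpolating with $0\le f_\pm\le1$ shows that $\rho$ and $J$ are bounded in $L^3([0,\tau]\times\mathbb R)$. It also shows that large values of $\mu$ contribute uniformly little to them.

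By Morrey's inequality, a subsequence of the fields converges locally uniformly. We take weak\* limits of $f_\pm$ and of the traces $f_\pm^a$. Equations (1.3), (1.4) and, on $\{E\ne0\}$, (1.5) are linear in these quantities, with coefficients that converge locally uniformly. They therefore pass to the limit. ∎

## Appendix A. Derivation of the plane-symmetric equations

Use units $\hbar=c=1$ and coordinates $(s,y)\in\mathbb R^{1+3}$. Absorb the charge $e$ into the potential $\mathsf V(s,y_3)$, so that Gauss's law reads $\partial_{y_3}^2\mathsf V=e^2\rho$.

A state that is invariant under transverse translations decomposes according to the transverse momentum $k\in\mathbb R^2$. The fibre Hamiltonians are

$$-i\alpha_3\partial_{y_3}+(\alpha_1k_1+\alpha_2k_2+m\beta)-\mathsf V.$$

The matrix in parentheses anticommutes with $\alpha_3$, and its square is $\mu^2=m^2+|k|^2$. Each fibre is therefore equivalent to two copies of $-i\sigma_3\partial_{y_3}+\mu\sigma_1-\mathsf V$.

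The density of states is $2\,dk/(2\pi)^2=\pi^{-1}\mu\,d\mu$. The cutoff $\mu\le\Lambda$ commutes with the dynamics and does not restrict the longitudinal momentum.

The transverse current vanishes by rotation invariance. So no magnetic field is generated, and Maxwell's equations reduce to the laws of Gauss and Ampère. The substitution $(t,x)=e(s,y_3)$, $V=e\mathsf V$, $\varepsilon=e^2$ gives (1.6)–(1.7).

## Appendix B. The Landau–Zener matrix

Let $E\ne0$, and let $\mathcal U(q)$ be the unitary fundamental solution of $iE\,\mathcal U'=h\,\mathcal U$. The derivative of $\mathcal U^*\Pi_\pm\mathcal U$ is $\mathcal U^*\Pi'_\pm\mathcal U$, which is integrable.

Hence there is an orthonormal basis of solutions $u_a^{\rm in}$ that become parallel to the $a$-th coordinate vector as $q\to-\operatorname{sgn}(E)\infty$. Likewise there is a basis $u_a^{\rm out}$ for $q\to\operatorname{sgn}(E)\infty$.

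The Landau–Zener formula [16, 24] states that

$$|\langle u_a^{\rm out},u_a^{\rm in}\rangle|^2=e^{-\pi\mu^2/|E|}=T.$$

We choose the phases, measurably in $(E,\mu)$, so that $\mathsf S_{ab}=\langle u_a^{\rm out},u_b^{\rm in}\rangle$ has the form given in (3.12).

If $Z$ solves (3.9), the matrices

$$Z^{\rm in}_{ab}=\langle u_a^{\rm in},Zu_b^{\rm in}\rangle,\qquad Z^{\rm out}_{ab}=\langle u_a^{\rm out},Zu_b^{\rm out}\rangle$$

do not depend on $q$. They have the properties used in Section 3.3.
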